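\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cnd}[thm]{Condition}
\numberwithin{equation}{section}

\newcommand{\SL}{\mathrm{SL}_2(\mathbb R)}
\newcommand{\GL}{\mathrm{GL}_2^+(\mathbb R)}
\newcommand{\lsr}{\check\rho}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\al}{\mathbb A}
\newcommand{\Hdim}{\dim_{\mathrm H}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Typical lower spectral radii]{Differences of Cantor sets and typical lower spectral radii}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}{\bf Abstract}\end{center}
{\footnotesize
We ask when the exponential growth of products of $2\times2$ matrices survives the insertion of a small proportion of foreign factors. We prove the conjecture, going back to Bochi and Fayad, that it does for every hyperbolic $H$ and almost every $Q$ in $\SL$. In fact a product of $n$ factors $H$ and $q$ factors $Q$, in any order, has norm at least $C^{-q}\rho(H)^n$. When $H$ is replaced by a uniformly hyperbolic family, the answer is governed by the Palis threshold for the difference of its two limit sets. We determine for Lebesgue almost every tuple in $\GL$ whether the lower spectral radius is continuous there, and find that the discontinuities have positive measure, as conjectured by Bochi and Morris. Behind these results is a general theorem: for almost every tuple in $\SL$, entropy minus Lyapunov exponent is an upper semicontinuous function of the invariant measure.\par}

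\section{Introduction}

The \emph{lower spectral radius} of a tuple $\bA=(A_1,\dots,A_M)$ of matrices is the slowest rate at which their products can grow:
\[
 \lsr(\bA):=\lim_{n\to\infty}\ \min_{i_1,\dots,i_n}\|A_{i_1}\cdots A_{i_n}\|^{1/n}.
\]
It is tied to the conjecture of Palis \cite{Pal} that the difference of two Cantor sets generically contains an interval when their dimensions add up to more than $1$. Moreira and Yoccoz \cite{MY} proved this for regular Cantor sets. For a natural class of random Cantor sets, Dekking and Kuijvenhoven \cite{DK} showed that the deciding quantity is instead the lower spectral radius of a tuple of $2\times2$ matrices. They evaluated it for one family of pairs, and asked how it can be found in general.

Bochi and Morris \cite{BM} analysed a basic obstacle: $\lsr$ is not continuous. Here is the simplest instance. Let $H\in\SL$ be hyperbolic, with spectral radius $\rho(H)>1$, let $Q$ be a rotation, and consider the pair $(H,tQ)$ with $t$ large. Each factor $tQ$ is expensive, so one expects $\lsr(H,tQ)=\rho(H)$. But if some power $Q^j$ carries the expanding direction of $H$ to the contracting one, then $H^nQ^jH^n$ is bounded, and $\lsr(H,tQ)=1$. This occurs for a dense set of rotations, and the value $1$ is then taken on a residual set. The question studied in this paper is:

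\medskip
\emph{For Lebesgue typical matrices, can a small proportion of foreign factors destroy the exponential growth of a product?}
\medskip

One says that $(H,Q)$ \emph{resists impurities} if there are $\eps>0$ and $\lambda>1$ such that every product of length $n$ with at most $\eps n$ factors $Q$ has norm at least $\lambda^n$. The problem of whether this happens for elliptic $Q$ was raised by Bochi and Fayad \cite{BF}. In \cite[Section 7]{BM} it is conjectured that almost every such pair resists impurities, and that the discontinuities of $\lsr$ have positive Lebesgue measure. Fayad and Krikorian \cite{FK} could allow $n^\alpha$ factors $Q$ for $\alpha<1/2$. The strongest earlier result that we know of is the following.

\begin{thm}[Avila and Roblin \cite{AR}]
Let $H\in\SL$ be hyperbolic. For almost every $Q\in\SL$, products of length $n$ of $H$ and $Q$ grow exponentially in $n$, provided that $Q$ occurs $o(n/(\log n\log\log n))$ times.
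\end{thm}

This says nothing about $\lsr$, for which a positive proportion of impurities must be allowed. In Section~\ref{s:cantor} we prove the first conjecture in a sharp form: for almost every $Q$, each impurity lowers the norm by at most a constant factor. In particular $\lsr(H,tQ)=\rho(H)$ for all large $t$. We also replace $H$ by a uniformly hyperbolic family. Its expanding and contracting directions form two limit sets. When these are Cantor sets with the usual separation, the family resists almost every elliptic impurity if their dimensions add up to less than $1$, and almost none if they add up to more than $1$.

In Section~\ref{s:class} we prove the second conjecture, by classifying the points of continuity up to a null set. At almost every tuple of $2\times2$ matrices with positive determinants, $\lsr$ is discontinuous exactly when the tuple is not dominated and its matrix of least determinant has real eigenvalues.

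Both conjectures follow from a theorem on the Lyapunov exponent $L(\mu)$ and the entropy $h(\mu)$ of a shift invariant measure, proved in Section~\ref{s:entropy}. For almost every tuple in $\SL$, and for \emph{all} convergent sequences $\mu_k\to\mu$,
\begin{equation}\label{e:usc}
 \limsup_{k\to\infty}\bigl(h(\mu_k)-L(\mu_k)\bigr)\le h(\mu)-L(\mu).
\end{equation}
Thus the exponent can drop by no more than the entropy does. An inequality in the same spirit, for ratios and in the different setting of smooth surface diffeomorphisms, is due to Buzzi, Crovisier and Sarig \cite{BCS}.

The main difficulty is that cancellations can be nested inside one another at all scales, while they all depend on the same parameter. They are therefore far from independent. We show in Section~\ref{s:loops} that a long product either splits into two with little cancellation, or arises from a slightly shorter product by one more cancellation. In the second case the loss in norm is balanced by the shrinking of the parameter interval on which it occurs. This leads to the basic result, which is stated in Section~\ref{s:basic} and proved in Section~\ref{s:proof}.

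\section{Construction}

Logarithms, also in entropies, are to base $2$, and $\|\cdot\|$ is the Euclidean operator norm. We write $C$ and $c$ for positive constants, which may change from line to line.

\subsection{Products and exponents}
Let $\al=\{1,\dots,M\}$. For a word $w=i_1\dots i_n$ over $\al$ put $|w|=n$ and $A_w=A_{i_1}\cdots A_{i_n}$. By submultiplicativity $\lsr(\bA)=\inf_w\|A_w\|^{1/|w|}$. For a tuple in $\SL$ we define
\[
 \ell(w):=\log\|A_w\|\ge0 .
\]
The shift invariant probability measures on $\al^{\mathbb Z}$ form a compact space in the weak topology. The \emph{Lyapunov exponent} of such a measure is
\[
 L(\mu):=\lim_{K\to\infty}L_K(\mu)=\inf_K L_K(\mu),\qquad
 L_K(\mu):=\frac1K\int\ell(i_1\dots i_K)\,d\mu .
\]
It is upper semicontinuous. The measure $\mu_w$ on the periodic orbit of a word $w$ satisfies
\begin{equation}\label{e:periodic}
 h(\mu_w)=0,\qquad L(\mu_w)\le\ell(w)/|w| .
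\end{equation}

A tuple $\bB$ in $\SL$ is \emph{uniformly hyperbolic} if $\|B_w\|\ge c\lambda^{|w|}$ for some $\lambda>1$ and all $w$. This is equivalent to the existence of a strictly invariant multicone \cite{ABY}. Hence it is an open condition, and it implies
\begin{equation}\label{e:UH}
 \|B_uB_v\|\ge c\,\|B_u\|\,\|B_v\|\qquad\text{for all words }u,v,
\end{equation}
with $c$ locally uniform in $\bB$.

\subsection{Rotating families}
Let $R_\theta$ be the rotation by the angle $2\pi\theta$, for $\theta\in[0,1)$.

\begin{defn}
Let $\bA$ be a tuple in $\SL$. Choose a set of \emph{fixed} letters, which is empty or indexes a uniformly hyperbolic tuple, and call the other letters \emph{moving}. The associated \emph{rotating family} is given by $A_i(\theta)=A_i$ for fixed $i$, and $A_i(\theta)=R_\theta A_i$ for moving $i$.
\end{defn}

Suppose that a Borel property holds for almost every $\theta$ in every rotating family. By Fubini's theorem and the invariance of Haar measure, it then holds for almost every tuple. When the parameter matters we write $\ell(w,\theta)$, and similarly for other quantities.

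\subsection{Paths in the hyperbolic plane}
Let $o$ be the point of the hyperbolic plane fixed by the rotations. Scale the metric $d$ so that $d(o,Ao)=\log\|A\|$. A word $w=i_1\dots i_n$ traces the path
\[
 x_j:=A_{i_1\dots i_j}\,o,\qquad 0\le j\le n .
\]
Its steps are bounded, and $d(x_a,x_b)=\ell(i_{a+1}\dots i_b)$ for $a\le b$.

We use two standard facts. First, the Gromov product $(x|y)_z:=\frac12\bigl(d(x,z)+d(z,y)-d(x,y)\bigr)$ satisfies
\begin{equation}\label{e:hyp}
 (x|y)_z\ge\min\{(x|x')_z,\,(x'|y)_z\}-C .
\end{equation}
Second, by Gromov's tree approximation \cite[Chapter 2]{GH}, for any points $x_0,\dots,x_n$ with $n\ge2$ there are points $y_0,\dots,y_n$ in a metric tree such that
\begin{equation}\label{e:tree}
 d(x_a,x_b)-C\log n\le d(y_a,y_b)\le d(x_a,x_b)\qquad\text{for all }a,b .
\end{equation}

\section{Splittings and loops}\label{s:loops}

This section concerns an arbitrary tuple in $\SL$. The constants depend only on $\max_i\|A_i\|$, so they are uniform in a rotating family.

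\subsection{Defect and depth}
The \emph{defect} of a factorization $w=uv$ is $\ell(u)+\ell(v)-\ell(w)$. It lies between $0$ and $2\ell(u)$.

\begin{defn}
Let $|w|=n$. A factorization $w=uv$ is a \emph{splitting} if $m:=\min(|u|,|v|)\ge n^{1/4}$ and its defect is at most $mn^{-1/8}$. A word that has no splitting is a \emph{loop}.
\end{defn}

The \emph{radius} and the \emph{depth} of $w$ are
\[
 r(w):=\max_j d(x_0,x_j),\qquad D(w):=\lceil 2r(w)+2\ell(w)\rceil\le C|w| .
\]
One should think of $2^{-D(w)}$ as the precision with which $\theta$ has to be known in order to follow the path of $w$. If $w=uv$ has defect at most $\delta$, then
\begin{equation}\label{e:depth}
 D(u),\,D(v)\le D(w)+2\delta+1 .
\end{equation}
Indeed $r(u)\le r(w)$, $r(v)\le r(w)+\ell(u)$ and $\ell(u)+\ell(v)\le\ell(w)+\delta$.

\subsection{The structure of a loop}
The next lemma says that a loop nearly closes up, and that removing two short ends leaves a path which again nearly closes up.

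\begin{lem}\label{l:loop}
Let $w$ be a loop of sufficiently large length $n$. Then $\ell(w)\le Cn^{1/4}$, and $w=uw'v$, where
\begin{enumerate}
\item[(i)] $c\sqrt n\le|u|,|v|\le3n^{5/8}$;
\item[(ii)] $\ell(w')\le C\log n$;
\item[(iii)] $D(w)\ge D(w')+\ell(u)+\ell(v)-Cn^{1/4}$;
\item[(iv)] $D(u),D(v)\le D(w')$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $y_0,\dots,y_n$ as in \eqref{e:tree}. The broken line through these points covers the segment $[y_0,y_n]$, so some $y_j$ is within $C$ of its midpoint. Cutting $w$ at $j$ has defect at most $C\log n<n^{1/8}$. As this is not a splitting, $\min(j,n-j)<n^{1/4}$. So the midpoint is within $Cn^{1/4}$ of an endpoint, and $\ell(w)\le Cn^{1/4}$.

Cutting at $\lfloor n/2\rfloor$ is not a splitting either, and has defect at most $2r(w)$. Hence $r(w)\ge n^{7/8}/5$.

Choose $p$ such that $d(y_0,y_p)$ is maximal, and let $z$ be the point of $[y_0,y_p]$ at distance $\sqrt n$ from $y_0$. Say that $y$ is \emph{beyond} $z$ if $z\in[y_0,y]$. Neither $y_0$ nor $y_n$ is beyond $z$. Let $[a,b]$ be the maximal interval of indices containing $p$ on which $y_j$ is beyond $z$. The segments $[y_{a-1},y_a]$ and $[y_b,y_{b+1}]$ contain $z$, so $y_a$ and $y_b$ are within $C$ of $z$. Cut $w$ at $a$ and $b$ to get $w=uw'v$. For $a\le j\le b$ we have $d(z,y_j)=d(y_0,y_j)-\sqrt n$. Therefore
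\begin{gather*}
 \ell(u)=\sqrt n+O(\log n),\qquad \ell(v)=\sqrt n+O(n^{1/4}),\\
 \ell(w')=O(\log n),\qquad r(w')=r(w)-\sqrt n+O(\log n).
\end{gather*}
This gives (ii), (iii) and the lower bound in (i).

The cuts at $a$ and $b$ have defect at most $3\sqrt n$ and are not splittings. So each lies within $3n^{5/8}$ of an end of $w$. Since $b-a\ge c\,r(w')\ge cn^{7/8}$, they lie at opposite ends, which completes (i). Finally $D(u),D(v)\le Cn^{5/8}$, whereas $D(w')\ge cn^{7/8}$.
\end{proof}

\subsection{Repeated splitting}
Errors will be absorbed by the concavity of $g(n):=n^{9/10}$. For $0<m\le n/2$ we have $g(m)\ge m(n/2)^{-1/10}$ and $g(n)-g(n-m)\le\frac9{10}m(n/2)^{-1/10}$. Thus
\begin{equation}\label{e:concave}
 g(m)+g(n-m)-g(n)\ge\tfrac1{10}\,mn^{-1/10}.
\end{equation}

\begin{lem}\label{l:decomp}
Let $N$ be large. Every word of length $n>N$ can be written as $w=w_1\dots w_k$, where each $w_i$ either has length in $[N^{1/4},N]$ or is a loop of length greater than $N$, and
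\[
 \ell(w)\ge\sum_i\ell(w_i)-nN^{-1/40}.
\]
\end{lem}

\begin{proof}
Split pieces longer than $N$ for as long as possible. By \eqref{e:concave} the defect of each splitting is at most the increase that it causes in $\sum_i g(|w_i|)$. All pieces have length at least $N^{1/4}$, so this sum never exceeds $nN^{-1/40}$.
\end{proof}

\section{The basic result with submultiplicative weights}\label{s:basic}

Fix a rotating family. Given weights $W(w,\theta)\ge0$, put
\[
 F(w,\theta):=\frac{W(w,\theta)}{\|A_w(\theta)\|}.
\]

\begin{cnd}\label{c:weights}
The weights are \emph{admissible at scale $N$} if
\[
 W(uv,\theta)\le W(u,\theta)\,W(v,\theta)\qquad\text{for all }u,v,\theta,
\]
and
\[
 \sum_{|w|=n}\sup_\theta F(w,\theta)\le N\qquad\text{for }1\le n\le N .
\]
\end{cnd}

No regularity in $\theta$ is required.

\begin{thm}\label{t:basic}
Let $N$ be sufficiently large, depending only on the rotating family, and let $W$ be admissible at scale $N$. Then there is a set $G\subset[0,1)$ of measure at least $1-N^{-2}$ such that
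\[
 \frac1n\log\sum_{|w|=n}F(w,\theta)\le2N^{-1/40}\qquad\text{for all }\theta\in G\text{ and }n>N .
\]
\end{thm}

The proof is given in Section~\ref{s:proof}.

The point is that $\|A_w\|^{-1}$ is \emph{super}multiplicative, so that short words ordinarily give only lower bounds for such sums. By the theorem they also give upper bounds, for most parameters. The example $H^nQ^jH^n$ shows that a dense set of parameters may have to be excluded.

\section{Higher order weights and entropy}\label{s:entropy}

We apply Theorem~\ref{t:basic} to weights that combine a Markov chain of high order with the norms of long blocks.

\subsection{Semicontinuity}

\begin{thm}\label{t:usc}
For almost every $\theta$ in any rotating family, the function $\mu\mapsto h(\mu)-L(\mu)$ is upper semicontinuous on the space of all invariant measures. The same holds for almost every tuple in $\SL^M$.
\end{thm}

\begin{proof}
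Let $p$ be a rational Markov kernel of some order $\tau\ge0$. By this we mean a function $p:\al^{\tau+1}\to\mathbb Q\cap(0,1]$ whose sum over the last letter is always $1$. For $w=i_1\dots i_n$ put
\[
 P(w):=\prod_{\tau<j\le n}p(i_{j-\tau}\dots i_j).
\]
Then $P(uv)\le P(u)P(v)$ and $\sum_{|w|=n}P(w)\le M^\tau$.

Let $K=N^2$. For an interval $I\subset\mathbb Z$ let $w_I$ be the block of $w$ occupying the positions in $I$, which may be empty. Define
\[
 \ell_K(w,\theta):=\frac1K\sum_{|I|=K}\ell(w_I,\theta),\qquad
 W(w,\theta):=P(w)\,2^{\ell_K(w,\theta)} .
\]
Since $\ell$ is subadditive, so is $\ell_K$. If $|w|=n\le N$, then at most $K$ of the intervals contain all positions of $w$, and at most $2n$ others contain some. Hence
\[
 \ell_K(w,\theta)\le\ell(w,\theta)+Cn^2/K\le\ell(w,\theta)+C .
\]
So $F(w,\theta)\le CP(w)$ for these words, and $W$ is admissible at scale $N$ once $N\ge CM^\tau$.

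There are countably many kernels. By the Borel--Cantelli lemma, for almost every $\theta$ the estimate of Theorem~\ref{t:basic} holds for every $p$ and all $N\ge N_0(p,\theta)$. This is a Borel property of the tuple, so it also holds for almost every tuple. Fix a tuple with this property.

For any invariant measure $\mu$, Jensen's inequality gives
\[
 \sum_{|w|=n}\mu[w]\bigl(\log F(w)-\log\mu[w]\bigr)\le\log\sum_{|w|=n}F(w),
\]
where $[w]$ is the cylinder of $w$. Divide by $n$ and let $n\to\infty$. We obtain
\begin{equation}\label{e:quant}
 h(\mu)-L(\mu)\le-\int\log p\,d\mu-L_{N^2}(\mu)+2N^{-1/40}.
\end{equation}
The right side is continuous in $\mu$. Its infimum over $p$ and $N\ge N_0(p,\theta)$ equals the left side, because $L_{N^2}(\mu)\to L(\mu)$ and $\inf_p\bigl(-\int\log p\,d\mu\bigr)=h(\mu)$. So $h-L$ is an infimum of continuous functions.
\end{proof}

\subsection{Continuity of the exponent}

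\begin{thm}\label{t:cont}
Suppose that $h-L$ is upper semicontinuous, as it is for almost every tuple. Then $L$ is continuous
\begin{enumerate}
\item[(a)] at every invariant measure of zero entropy;
\item[(b)] at every ergodic measure $\mu$ with $h(\mu)<L(\mu)$.
\end{enumerate}
\end{thm}

\begin{proof}
Only lower semicontinuity is in question. By \eqref{e:usc} we have $\liminf L(\mu_k)\ge L(\mu)-h(\mu)$, which gives (a).

For (b) let $\lambda=L(\mu)$ and $\eps>0$. The set $\mathcal H=\{\nu:h(\nu)\ge L(\nu)\}$ is compact and convex, and does not contain $\mu$. So there is a continuous function $\varphi$ with $\int\varphi\,d\mu=0$ and $\int\varphi\,d\nu>\lambda$ for all $\nu\in\mathcal H$. Let $\psi$ be the absolute value of a long Birkhoff average of $\varphi$. By ergodicity we can arrange that $\int\psi\,d\mu<\eps$, and still $\int\psi\,d\nu>\lambda$ on $\mathcal H$.

By Lemma~\ref{l:loop}, \eqref{e:periodic} and \eqref{e:usc}, the measures $\mu_w$ of longer and longer loops accumulate only on $\mathcal H$. So if $N$ is large, the Birkhoff average of $\psi$ is at least $\lambda$ along any block, of any sequence, that is a loop longer than $N$.

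Let $E_N$ be the set of sequences having a block $v$ which contains position $0$, has length in $[N^{1/4},N]$, and satisfies $\ell(v)<(\lambda-\eps)|v|$. This set is open and closed. By Oseledets' theorem, for $\mu$-almost every sequence there is a vector that grows at rate $\lambda$ in forward time and decays at rate $\lambda$ in backward time. Thus $\mu(E_N)\to0$.

Put $\chi=\psi+\lambda1_{E_N}$, and apply Lemma~\ref{l:decomp} to a long block of an arbitrary sequence. For each piece $w_i$, the sum of $\ell(w_i)$ and the Birkhoff sum of $\chi$ along $w_i$ is at least $(\lambda-\eps)|w_i|$. Adding up and integrating, we get for every invariant $\nu$
\[
 L(\nu)\ge\lambda-\eps-N^{-1/40}-\int\chi\,d\nu .
\]
Now let $\nu\to\mu$, then $N\to\infty$, and then $\eps\to0$.
\end{proof}

\section{The Cantor set connection}\label{s:cantor}

Let $\bB$ be a uniformly hyperbolic tuple in $\SL$. Along any infinite word, the points $B_{i_1}\cdots B_{i_n}o$ form a quasi-geodesic ray, and so do the points $B_{i_1}^{-1}\cdots B_{i_n}^{-1}o$. Let $K^+$ and $K^-$ be the sets of endpoints of these two kinds of rays. These are the expanding and the contracting directions of $\bB$. Put
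\[
 \delta(\bB):=\inf\Bigl\{s>0:\sum_w\|B_w\|^{-2s}<\infty\Bigr\}.
\]
The endpoints of the rays with a given beginning $w$ lie in an arc whose length is comparable to the inverse square of the norm of the corresponding product. Hence $\Hdim K^\pm\le\delta(\bB)$. We call $\bB$ \emph{separated} if the $B_i$ map some closed arc to disjoint subarcs of its interior, and their inverses do the same for the complementary arc. In that case $\Hdim K^\pm=\delta(\bB)$ by Bowen's formula.

\subsection{A dimension characterization}

\begin{thm}\label{t:imp}
Let $\bB$ be a uniformly hyperbolic tuple in $\SL$.
\begin{enumerate}
\item[(a)] Suppose that $2\delta(\bB)<1$, and let $Q_0\in\SL$. For almost every $\theta$, the matrix $Q=R_\theta Q_0$ admits a constant $C$ such that
\begin{equation}\label{e:imp}
 \|B_{w_0}QB_{w_1}Q\cdots QB_{w_q}\|\ge C^{-q}\prod_{t=0}^q\|B_{w_t}\|
\end{equation}
for all $q$ and all words $w_0,\dots,w_q$, possibly empty. Consequently $\lsr(\bB,tQ)=\lsr(\bB)>1$ for all large $t$.
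\item[(b)] Suppose that $\Hdim K^++\Hdim K^->1$. For almost every elliptic $Q$ there is a $j\ge1$ such that $\|B_uQ^jB_v\|$ is bounded along a sequence of arbitrarily long words $u,v$. Consequently $\lsr(\bB,tQ)=1$ for all $t\ge1$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of (a)]
Consider the rotating family in which the letters of $\bB$ are fixed and the letter of $Q$, the impurity, is moving. Take $\theta$ as in Theorem~\ref{t:usc}.

There is an $s<1$ with $\sum_w\|B_w\|^{-s}<\infty$. If an invariant measure $\mu$ gives the impurity frequency zero, Jensen's inequality yields $h(\mu)\le sL(\mu)$. By uniform hyperbolicity there is then a $\gamma>0$ with $h(\mu)-L(\mu)<-\gamma$ for all such $\mu$. The set $\{h-L\ge-\gamma\}$ is compact, so on it the frequency of the impurity exceeds some $\eps_0>0$. By \eqref{e:periodic},
\begin{equation}\label{e:resist}
 \ell(w)\ge\gamma|w|\quad\text{whenever $w$ has at most $\eps_0|w|$ impurities.}
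\end{equation}

It remains to sharpen this to \eqref{e:imp}. Let $w$ have length $n$ and $q$ impurities. Let $T$ be a large integer, and $0<\eps<\min(\eps_0,1/T)$. Call an index $j\in\{0,\dots,n\}$ \emph{calm} if in every block of $w$ that starts or ends at the cut $j$, the frequency of impurities is at most $\eps$. We claim that
\begin{equation}\label{e:calm}
 (x_a|x_b)_{x_j}\le C\qquad\text{if $j$ is calm and }a\le j\le b .
\end{equation}
Let $a'=\max(a,j-T)$ and $b'=\min(b,j+T)$. There is no impurity between $a'$ and $b'$, so $(x_{a'}|x_{b'})_{x_j}\le C$ by \eqref{e:UH}. By \eqref{e:resist} we have $d(x_j,x_{j+i})\ge\gamma i$. So the step from $x_{j+i}$ to $x_{j+i+1}$ subtends an angle at most $C4^{-\gamma i}$ at $x_j$. Summing over $i\ge T$ shows that $(x_{b'}|x_b)_{x_j}\ge\gamma T-C$, unless $b'=b$. The same holds for $a'$ and $a$. None of these constants depends on $T$. For large $T$, inequality \eqref{e:hyp} applied to the chain $x_{a'},x_a,x_b,x_{b'}$, with repetitions omitted, now gives \eqref{e:calm}.

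By the maximal inequality at most $2q/\eps$ indices are not calm. Cut $w$ at each calm index with a neighbour that is not calm. There are at most $4q/\eps$ cuts, and by \eqref{e:calm} each has bounded defect. In each piece, either all indices are calm, or every letter is adjacent to an index that is not. The pieces of the first kind contain no impurity, and those of the second kind have total length at most $4q/\eps$. By subadditivity,
\[
 \ell(w)\ge\sum_{v\text{ of the first kind}}\ell(v)-Cq/\eps\ \ge\ \sum_{t=0}^q\ell(w_t)-Cq/\eps .
\]
This is \eqref{e:imp}. Since $\|B_v\|\ge\lsr(\bB)^{|v|}$ for all $v$, the last assertion holds for $t\ge C\lsr(\bB)$.
\end{proof}

\begin{proof}[Proof of (b)]
We adapt the potential theoretic proof of Marstrand's projection theorem; see \cite[Chapter 9]{Mat}. Work in the disc model. Take Frostman measures $\nu^\pm$ on $K^\pm$ with positive exponents adding up to more than $1$. They have no atoms, so after restricting them we may assume that they live on disjoint closed arcs $I^\pm$. The product $\nu=\nu^+\times\nu^-$ has finite $1$-energy.

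For $z$ in the disc and $(\xi,\eta)\in I^+\times I^-$, let $\pi_z(\xi,\eta)$ be the harmonic measure, seen from $z$, of the positively oriented arc from $\xi$ to $\eta$. The rotation about $z$ by $2\pi\alpha$ maps $\xi$ to $\eta$ exactly when $\alpha\equiv\pi_z(\xi,\eta)$ modulo $1$. We can write
\[
 \pi_z(\xi,\eta)-\pi_z(\xi',\eta')=aP^+(z)+bP^-(z),
\]
where $|a|\asymp|\xi-\xi'|$, $|b|\asymp|\eta-\eta'|$, and $P^\pm$ are Poisson integrals of probability measures on $I^\pm$.

The gradients of $\log P^+$ and $\log P^-$ differ at every $z$. To see this, move $z$ to the centre by a M\"obius map. There the gradients are twice the barycentres of two probability measures on disjoint closed arcs, and such arcs have disjoint convex hulls. So for $(a,b)\ne(0,0)$ the function $aP^++bP^-$ has no critical zero. By compactness, for every compact subset $U$ of the disc,
\[
 \operatorname{area}\{z\in U:|aP^+(z)+bP^-(z)|\le\epsilon\}\le\frac{C_U\,\epsilon}{|a|+|b|}.
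\]
Integrating with respect to $\nu\times\nu$ and using Fatou's lemma, we find
\[
 \int_U\int\liminf_{\epsilon\to0}\frac{\pi_z\nu([y-\epsilon,y+\epsilon])}{\epsilon}\,d\pi_z\nu(y)\,dz<\infty .
\]
Hence $\pi_z\nu$ is absolutely continuous for almost every $z$, and its support has positive measure. By ergodicity of the doubling map, almost every $\alpha$ has a positive multiple in this support, modulo $1$.

Thus for almost every elliptic $Q$ there are $j\ge1$, $\xi\in K^+$ and $\eta\in K^-$ with $Q^j\xi=\eta$. Two quasi-geodesic rays with the same endpoint stay a bounded distance apart. So $\log\|B_uQ^jB_v\|=d(B_u^{-1}o,Q^jB_vo)$ is bounded for suitable arbitrarily long $u,v$. This gives $\lsr(\bB,tQ)\le1$. The reverse inequality holds because all determinants are at least $1$.
\end{proof}

A single hyperbolic matrix has $\delta=0$, so part (a) settles the problem of Bochi and Fayad.

\begin{cor}\label{c:BF}
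Let $H\in\SL$ be hyperbolic. For almost every rotation $Q$, and for almost every $Q\in\SL$, there is a $C$ such that every product of $n$ factors $H$ and $q$ factors $Q$ has norm at least $C^{-q}\rho(H)^n$. In particular $(H,Q)$ resists impurities, and $\lsr(H,tQ)=\rho(H)$ for all large $t$.
\end{cor}

\subsection{Scope of the theorems}
For separated tuples, Theorem~\ref{t:imp} leaves open only the case $\Hdim K^++\Hdim K^-=1$.

Part (b) also shows that the coefficient of the entropy in Theorem~\ref{t:usc} cannot be lowered. Let $0<\kappa<1$, and take a separated $\bB$ with $1<2\delta(\bB)<1/\kappa$, which is an open condition. For almost every elliptic $Q$, the periodic measures of the products $B_uQ^jB_v$ have exponents tending to $0$. They accumulate on a measure $\mu$ without impurities, for which $h(\mu)\le2\delta(\bB)L(\mu)$, and so $\kappa h(\mu)-L(\mu)<0$. Thus $\kappa h-L$ fails to be upper semicontinuous for a set of tuples of positive measure.

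The method produces no explicit resistant pair. It uses the sign of the determinant in Lemma~\ref{l:wegner} and the geometry of the hyperbolic plane in Lemma~\ref{l:loop}, so we make no claim for negative determinants or larger matrices. The expectation matrices of \cite{DK} are non-negative and form a null set of tuples. Our results concern the general problem raised there, and do not evaluate $\lsr$ for those particular tuples.

\section{Classifying the points of continuity}\label{s:class}

A tuple $\bA$ in $\GL$ is \emph{dominated} if the normalized tuple $(A_i/\sqrt{\det A_i})$ is uniformly hyperbolic. Put $\Delta(\bA):=\min_i\sqrt{\det A_i}$. Clearly $\lsr\ge\Delta$. The following fact is due to Bochi and Morris \cite{BM}; we recall the reason for it.

\begin{lem}\label{l:BM}
Suppose that $\bA$ is not dominated, and that $A_1$ has distinct real eigenvalues and strictly smaller determinant than the other $A_i$. Then $\bA$ is a limit of tuples with $\lsr=\Delta$.
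\end{lem}

\begin{proof}
We keep the determinants fixed and perturb the normalized tuple. By a result of Avila (see \cite{Yoc} and \cite{ABY}), a tuple in $\SL$ that is not uniformly hyperbolic is a limit of tuples having an elliptic product $E$. Take such a tuple, and multiply all its matrices by $R_\theta$. The rotation angle of $E$ is strictly monotone in $\theta$. So for large $j$ there is a small $\theta$ for which $E^j$ carries the expanding direction of $A_1$ to the contracting one. The normalized products $A_1^nE^jA_1^n$ are then bounded in $n$, and $\lsr=\Delta$.
\end{proof}

\begin{thm}\label{t:class}
Let $M\ge2$. For Lebesgue almost every $\bA\in\GL^M$ the following holds.
\begin{itemize}
\item If $\bA$ is dominated, or its matrix of least determinant has non-real eigenvalues, then $\lsr$ is continuous at $\bA$.
\item In all other cases $\lsr$ is discontinuous at $\bA$, and
\[
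 \liminf_{\bA'\to\bA}\lsr(\bA')=\Delta(\bA)<\lsr(\bA).
\]
\end{itemize}
In particular the discontinuities of $\lsr$ have full measure in a non-empty open set.
\end{thm}

\begin{proof}
Discarding a null set, we may assume that the determinants are distinct, that no $A_i$ has a double eigenvalue, and that the normalized tuple satisfies the conclusion of Theorem~\ref{t:usc}. After relabelling and scaling, $1=\det A_1<\det A_2<\dots<\det A_M$.

If $A_1$ has non-real eigenvalues, then $\lsr=\Delta$ near $\bA$. If $\bA$ is dominated, put $a_n=\min_{|w|=n}\|A_w\|$. By \eqref{e:UH} we have $(ca_n)^{1/n}\le\lsr\le a_n^{1/n}$ near $\bA$. So there $\lsr$ is a uniform limit of continuous functions.

In the remaining case $A_1$ is hyperbolic, and Lemma~\ref{l:BM} identifies the lower limit as $\Delta(\bA)=1$. By Theorem~\ref{t:cont}(a), the exponent of the normalized tuple is continuous at the point mass on $\dots111\dots$, where it is positive. By \eqref{e:periodic} there are then $\eps,\gamma>0$ such that $\|A_w\|\ge2^{\gamma|w|}$ whenever at most $\eps|w|$ letters of $w$ differ from $1$. Every other word has
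\[
 \|A_w\|\ge\sqrt{\det A_w}\ge(\det A_2)^{\eps|w|/2}.
\]
Hence $\lsr(\bA)>1$.

For the last assertion, take the open set where $A_1$ has the least determinant and distinct real eigenvalues, and $A_2$ has non-real eigenvalues.
\end{proof}

\section{A proof for the basic result}\label{s:proof}

We now prove Theorem~\ref{t:basic}, by induction on the length of the words and exclusion of parameters. The scheme is related to multiscale analysis \cite{FS}, with Lemma~\ref{l:wegner} in the role of Wegner's estimate \cite{Weg}. To each word and parameter we attach a dyadic interval of length $2^{-D(w,\theta)}$. For each interval we sum over the words attached to it, and we let every word choose its own worst parameter in the interval. This is what allows us to do without independence. The sums are then estimated on average over the intervals, and the intervals far above the average are discarded.

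A dyadic interval $J\subset[0,1)$ is taken half-open, and has \emph{level} $k(J)$ if $|J|=2^{-k(J)}$. Constants in this section depend only on the rotating family.

\subsection{A word is rarely a loop}
The first step uses the familiar monotonicity of a product in the angle of rotation (compare \cite{AB}).

\begin{lem}\label{l:wegner}
Let $w$ be a word of large length $n$. There are at most $2^{Cn^{1/4}}$ dyadic intervals $J$ containing a $\theta$ at which $w$ is a loop and $D(w,\theta)=k(J)$.
\end{lem}

\begin{proof}
Let $w=i_1\dots i_n$, and let $S$ be the set of $j<n$ for which $i_{j+1}$ is moving. For a unit row vector $e$ put $e_j=eA_{i_1\dots i_j}(\theta)$. A matrix $A\in\SL$ acts on directions with derivative $\|v\|^2/\|vA\|^2$ at $v$. So as $\theta$ increases, $e_n$ turns monotonically, with angular speed
\[
 2\pi\sum_{j\in S}\|e_j\|^2/\|e_n\|^2 .
\]
Over the whole parameter range it makes exactly $\#S$ turns, as one sees by deforming all $A_i$ to the identity. Adding over the two basis vectors $e$ gives
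\begin{equation}\label{e:turns}
 \int_0^1\sum_{j\in S}\frac{\|A_{i_1\dots i_j}(\theta)\|^2}{\|A_w(\theta)\|^2}\,d\theta\le2n .
\end{equation}

For given $\theta$ choose $p$ with $d(x_0,x_p)=r(w)$. Let $[a,b]$ be the maximal interval containing $p$ such that $i_{a+1},\dots,i_b$ are fixed letters; possibly $a=b=p$. By \eqref{e:UH} we have $(x_a|x_b)_{x_p}\le C$. By \eqref{e:hyp} one of $(x_0|x_a)_{x_p}$ and $(x_0|x_b)_{x_p}$ is bounded too. So one of $x_a,x_b$ is at distance at least $r(w)-C$ from $x_0$. Each of $a,b$ is $0$, or $n$, or within $1$ of an element of $S$. Hence \eqref{e:turns} implies
\begin{equation}\label{e:wegner}
 \int_0^14^{\,r(w,\theta)-\ell(w,\theta)}\,d\theta\le Cn .
\end{equation}

Let $T=Cn^{1/4}$ be the bound on $\ell$ from Lemma~\ref{l:loop}. The parameters at which $w$ is a loop of depth $k$ belong to
\[
 \Theta_k=\{\theta:\ \ell(w,\theta)\le T,\ \ 2r(w,\theta)\ge k-2T-1\}.
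\]
By \eqref{e:wegner}, this set has measure at most $Cn2^{4T-k}$. For each prefix $u$ of $w$, the function $\|A_u\|^2+\|A_u\|^{-2}=\operatorname{tr}(A_u^{\mathsf T}A_u)$ is a trigonometric polynomial of degree at most $2n$. So $\Theta_k$ is a union of at most $Cn^2$ intervals, and it meets at most $Cn2^{4T}+Cn^2$ dyadic intervals of level $k$. Now sum over $k\le Cn$.
\end{proof}

\subsection{Excluding parameters}
We define decreasing sets $G_n$, with $G_n=[0,1)$ for $n\le N$. Given $G_{n-1}$, put
\begin{align*}
 Z_n(J)&:=\sum_{|w|=n}\sup\bigl\{F(w,\theta):\theta\in J\cap G_{n-1},\ D(w,\theta)=k(J)\bigr\},\\
 Y_n&:=\sum_J|J|\,Z_n(J),
\end{align*}
where $\sup\emptyset=0$ and $J$ runs over all dyadic intervals. Only the levels $k(J)\le Cn$ contribute, and the suprema are finite by Condition~\ref{c:weights}. For $n>N$, obtain $G_n$ from $G_{n-1}$ by removing every $J$ with $Z_n(J)>n^3Y_n$. This removes measure at most $n^{-3}$. So $G:=\bigcap_nG_n$ has measure at least $1-N^{-2}$.

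Let
\[
 f(n):=2nN^{-1/40}-n^{9/10}.
\]
We shall prove for all $n\ge N^{1/4}$ the statement
\begin{equation}\label{e:IH}
 Y_n\le2^{f(n)},\qquad\text{and}\qquad Z_n(J)\le n^32^{f(n)}\ \text{ if }J\cap G_n\ne\emptyset .
\end{equation}
For $N^{1/4}\le n\le N$ it holds because $Z_n(J)\le N\le n^4$, $Y_n\le Cn^5$ and $f(n)\ge n^{9/10}$. For $n>N$ the second half follows from the first, by the definition of $G_n$.

\begin{lem}\label{l:local}
Suppose that \eqref{e:IH} holds for a length $a<n$. Then for every dyadic interval $J$ and every $t\ge0$,
\[
 \sum_{|u|=a}\sup\bigl\{F(u,\theta):\theta\in J\cap G_{n-1},\ D(u,\theta)\le k(J)+t\bigr\}\le Cn^42^{t+f(a)} .
\]
\end{lem}

\begin{proof}
The depth takes at most $Cn$ values $k$. For each $k\le k(J)+t$, at most $2^t$ dyadic intervals of level $k$ meet $J$. Only those that meet $G_{n-1}\subset G_a$ matter, and each contributes at most $a^32^{f(a)}$.
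\end{proof}

Now let $n>N$, and assume \eqref{e:IH} for all lengths in $[N^{1/4},n)$. Define $Z_n^{\rm s}(J)$ and $Y_n^{\rm s}$ by restricting the suprema to parameters at which $w$ has a splitting. Define $Y_n^{\rm l}$ by restricting them to parameters at which $w$ is a loop. Then $Y_n\le Y_n^{\rm s}+Y_n^{\rm l}$.

\subsection{Words that split}

\begin{lem}\label{l:splitsum}
If $N$ is large, then $Y_n^{\rm s}\le\frac12\,2^{f(n)}$.
\end{lem}

\begin{proof}
Let $w=uv$ be a splitting at $\theta$ whose shorter part has length $m$, and put $\delta=mn^{-1/8}$. Then
\[
 F(w,\theta)\le2^\delta F(u,\theta)F(v,\theta).
\]
By \eqref{e:depth} we may apply Lemma~\ref{l:local}, with $t=2\delta+1$, to both factors. Using \eqref{e:concave}, we obtain
\begin{align*}
 Z_n^{\rm s}(J)&\le Cn^8\sum_{n^{1/4}\le m\le n/2}2^{\,5mn^{-1/8}+f(m)+f(n-m)}\\
 &\le Cn^8\,2^{f(n)}\sum_{n^{1/4}\le m\le n/2}2^{\,5mn^{-1/8}-\frac1{10}mn^{-1/10}} .
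\end{align*}
For large $n$ the last exponent is at most $-n^{3/20}/20$. The intervals of the relevant levels have total length at most $Cn$, and the lemma follows.
\end{proof}

\subsection{Loops}

\begin{lem}\label{l:loopsum}
If $N$ is large, then $Y_n^{\rm l}\le\frac12\,2^{f(n)}$.
\end{lem}

\begin{proof}
The quantity $Y_n^{\rm l}$ is a sum over pairs $(w,J)$. For each pair with a non-zero term, choose a parameter $\theta\in J\cap G_{n-1}$ that realizes at least half of the supremum. At this parameter $w$ is a loop of depth $k(J)$. Write $w=uw'v$ as in Lemma~\ref{l:loop}, and let $J'$ be the dyadic interval of level $D(w',\theta)$ that contains $\theta$. By (iii),
\[
 |J|\le2^{Cn^{1/4}}\frac{|J'|}{\|A_u(\theta)\|\,\|A_v(\theta)\|}.
\]
Moreover $F(w,\theta)\le W(w,\theta)\le W(u,\theta)W(w',\theta)W(v,\theta)$. Together with (ii), this gives
\begin{equation}\label{e:balance}
 |J|\,F(w,\theta)\le2^{Cn^{1/4}}\,F(u,\theta)\,F(v,\theta)\cdot|J'|\,F(w',\theta).
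\end{equation}
This is the balance announced in the introduction.

The quadruple $(u,w',v,J')$ determines $w$. By Lemma~\ref{l:wegner} it therefore arises from at most $2^{Cn^{1/4}}$ pairs $(w,J)$. Fix $a=|u|$ and $b=|v|$, and sum \eqref{e:balance} as follows. For given $w'$ and $J'$, the sums over $u$ and $v$ are bounded by Lemma~\ref{l:local}, applied to $J'$ with $t=0$; this is allowed by (iv). The remaining sum over $w'$ and $J'$ is at most $Y_{n-a-b}$, since $\theta\in J'\cap G_{n-1}$ and $D(w',\theta)=k(J')$. Hence
\[
 Y_n^{\rm l}\le2^{Cn^{1/4}}\sum_{c\sqrt n\,\le\, a,b\,\le\,3n^{5/8}}2^{f(a)+f(b)+f(n-a-b)} .
\]
Since $g(a)+g(b)\ge g(a+b)$, inequality \eqref{e:concave} shows that each exponent in the sum is at most $f(n)-cn^{2/5}$. For large $n$ this gain outweighs both the factor $2^{Cn^{1/4}}$ and the number of terms.
\end{proof}

Lemmas~\ref{l:splitsum} and~\ref{l:loopsum} complete the induction. Finally let $\theta\in G$ and $n>N$. Sorting the words by their depth at $\theta$, we find
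\[
 \sum_{|w|=n}F(w,\theta)\le\sum_{J\ni\theta}Z_n(J)\le Cn^42^{f(n)}\le2^{2nN^{-1/40}} .
\]
This proves Theorem~\ref{t:basic}.\qed

\end{document}
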